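\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Col}{Col}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\BC}{\mathsf{B}}
\newcommand{\Sy}{\mathsf{S}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\mathrel{\varepsilon}}

\begin{document}

\title{Ordinal Analysis Beyond Choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper carries out an ordinal analysis of $\ZF$ together with the axioms ``there are at least $N$ Berkeley cardinals'', a theory which refutes the axiom of choice and proves the consistency of Reinhardt cardinals. The ordinals come from a game in which one player asks for copies of finite self-distributive tables and the other has to supply them. Cut-elimination turns a proof of a false $\Pi^1_1$ sentence into a winning strategy for the first player, and Berkeley cardinals give a winning strategy for the second. We obtain explicit primitive recursive orderings whose well-foundedness axiomatizes the $\Pi^1_1$ consequences of the theory. If the theory is $\Pi^1_1$-sound, their sum is its proof-theoretic ordinal.
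\end{abstract}

\maketitle

\section{Introduction}

This paper carries out an ordinal analysis of large cardinal axioms which contradict the axiom of choice. Let $\BC_N$ be $\ZF$ plus ``there are at least $N$ Berkeley cardinals'', and let $\BC=\bigcup_N\BC_N$. We define primitive recursive trees $\Tr_N$ by a rule for copying finite tables. The definition does not mention formulas, proofs or sets. We show (Theorem \ref{thm:main}) that
\begin{itemize}
\item $\BC_{N+1}$ proves that $\Tr_N$ is well-founded, and
\item every $\Pi^1_1$ theorem of $\BC_N$ follows in $\ACA$ from the well-foundedness of $\Tr_N$.
\end{itemize}
So if $\BC$ is $\Pi^1_1$-sound, its proof-theoretic ordinal is the sum of the Kleene--Brouwer orderings of these trees.\footnote{The consistency of such axioms is disputed: see \cite{BKW} for the problem and \cite{McCallum} for a claimed refutation. The two displayed statements do not depend on the answer. If $\BC_N$ is inconsistent, they say that $\Tr_N$ has an infinite branch.} In particular, we get a consistency proof by transfinite induction for $\ZF$ with a Reinhardt cardinal.

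To our knowledge, the strongest theories with published recursive ordinal analyses are near second-order arithmetic. Arai \cite{Arai} has announced an analysis at that level. Towsner \cite{Towsner} gave a cut-elimination procedure for second-order arithmetic with qualitative bounds, leaving explicit notations open, and later introduced notations for weaker theories \cite{Poly}. For stronger set theories, Arai has hydra games whose labels include function symbols defined by a $\mu$-operator \cite{AraiHydra}. Friedman has announced combinatorial equivalents of the consistency of huge cardinals, and suggested that they should extend to the choiceless axioms \cite{Friedman}.

Our starting point is Towsner's treatment of Buchholz's $\Omega$ rule \cite{Buchholz01}. With this rule, one proves an existential statement by saying what one would do with a refutation of it. The difficulty is that the refutation may have to be used on objects of a higher level than it was made for. Towsner's answer is that a function on proofs which is given by a uniform description can be lifted to a larger domain.

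We apply this idea to elementarity. Suppose we have proved $j(A)$ and wish to conclude $A$. Given a refutation of $A$, we relabel it by $j$, together with the part of the surrounding proof on which it depends. The result is a refutation of $j(A)$. It mentions new levels and new embeddings, such as the images under $j$ of other embeddings, and we need to know how these are related to the old ones. We leave those finitely many decisions to an opponent. If we then forget the formulas, cut-elimination becomes a game about finite tables.

It remains to show that the opponent can make this process stop. He interprets the tables in a chain of models of $\ZF$, and each step lowers the ordinal height of the first model. To copy part of the chain he must first make it small enough for an embedding to act on it. Without choice we cannot do this by taking a Skolem hull. Instead we apply the embedding to the \emph{statement} that a small copy exists in a forcing extension, and obtain that statement from Shoenfield absoluteness.

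Several other ingredients are borrowed. The rule that selects what to copy is modeled on Buchholz's hydra \cite{Buchholz87}, and the word ``worm'' is Beklemishev's \cite{Bek}. Tables are finite pieces of the kind of algebra of embeddings studied by Laver \cite{Laver} and by Dougherty and Jech \cite{DJ}. Finite diagrams of elementarity, and operations that copy them, appear in work of Carlson \cite{Carlson}, Hunter \cite{Hunter} and Qi \cite{Qi}. Reading cut-elimination as a debate goes back to Coquand \cite{Coquand}.

Our orderings come from game trees, and we do not give normal forms for their elements. The analysis is exact for $\BC$. For a single Reinhardt cardinal, for $\ZFC$ and for second-order arithmetic it gives only upper bounds.

\section{Berkeley Cardinals}

In this section we work in $\ZF$.

\begin{definition}[\cite{BKW}]
An ordinal $\delta$ is \emph{Berkeley} if for every transitive set $M$ with $\delta\in M$ and every $\eta<\delta$ there is an elementary $j:M\to M$ with $\eta<\crit j<\delta$.
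\end{definition}

We call $\gamma$ \emph{worldly} if $V_\gamma\models\ZF$. We use the following standard facts. Let $\gamma$ be a limit ordinal, let $j:V_\gamma\to V_\gamma$ be elementary with critical point $\kappa_0$, and put $\kappa_{n+1}=j(\kappa_n)$ and $\lambda=\sup_n\kappa_n$. Then $j$ is the identity on $V_{\kappa_0}$, no function from an element of $V_{\kappa_0}$ is cofinal in $\kappa_0$, and $V_{\kappa_0}\prec V_{\kappa_1}\prec\cdots\prec V_\lambda$. So $\kappa_0$ and $\lambda$ are worldly. The worldly ordinals below $\kappa_0$ have order type $\kappa_0$, since $j$ moves the set of them.

\begin{lemma}\label{lem:berk}
Let $\delta$ be Berkeley and $\eta<\delta$.
\begin{enumerate}
\item If $\gamma>\delta$ is a limit and $a\in V_\gamma$, there is an elementary $j:V_\gamma\to V_\gamma$ with $j(a)=a$ and $\eta<\crit j<\delta$.
\item There are a worldly $\lambda<\delta$ and a nontrivial elementary $d:V_\lambda\to V_\lambda$ with $\crit d>\eta$.
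\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply the definition to the transitive closure of $\{\langle V_\gamma,a\rangle\}$, in which $V_\gamma$ and $a$ are definable.

For (2), take $j$ as in (1) with $a=\delta$. Its critical sequence has supremum $\lambda\le\delta$, and if $\lambda<\delta$ we restrict $j$ to $V_\lambda$. Otherwise apply (1) again, with this critical sequence as $a$. The new embedding fixes an ordinal between its critical point and $\delta$, so its own critical sequence is bounded below $\delta$.
\end{proof}

Given two Berkeley cardinals, there are therefore a critical point $\kappa$ above the first and a nontrivial elementary $j:V_\kappa\to V_\kappa$. Then $(V_\kappa,V_{\kappa+1})$ is a model of second-order $\ZF$ with a Reinhardt cardinal.

\section{Copying Finite Tables}

\subsection{Tables}

We consider structures with a total preorder $\preceq$, a partial binary operation $\cdot$, and a binary relation ``$e$ is trivial below $x$''. We write $\prec$ and $\sim$ for the strict part and the equivalence relation of $\preceq$. We regard $\cdot$ as a ternary relation. So every subset is a substructure, and an \emph{embedding} is an injection which preserves and reflects all three relations.

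\begin{definition}
A \emph{table} is a finite structure $P$ of this kind, whose elements we call \emph{points}, such that:
\begin{itemize}
\item[(T1)] if $e\cdot x=y$ then $x\prec e$ and $y\prec e$,
\item[(T2)] for each $e$, the map $x\mapsto e\cdot x$ is an embedding of its domain into $P$,
\item[(T3)] if $e$ is trivial below $x$, $y\prec x$, and $e\cdot y$ is defined, then $e\cdot y=y$.
\end{itemize}
\end{definition}
Condition (T2) includes a partial form of the law $e\cdot(x\cdot y)=(e\cdot x)\cdot(e\cdot y)$. We also use a formal symbol $\id$, with $\id\cdot x=x$ for all $x$.

\begin{example}\label{ex:sets}
In a model of $\ZF$, let $x\preceq y$ mean $\rank x\le\rank y$. If $e:V_\gamma\to V_\gamma$ is elementary and $\gamma$ is worldly, let $e\cdot x=e(x)$ for $x\in V_\gamma$, and call $e$ trivial below $y$ if it fixes every $x\prec y$ in $V_\gamma$. For any other $e$, no $e\cdot x$ is defined and $e$ is trivial below nothing. Then every finite set is a table. For limit $\mu$, the relations among elements of $V_\mu$ depend only on $V_\mu$.
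\end{example}

From now on we fix $N$.

\begin{definition}
The table $H$ has the points
\[\delta_1\prec\cdots\prec\delta_N\prec\kappa_0\prec\kappa_1\prec\kappa_2\prec d\prec\tau_0\prec\tau_1.\]
Its only other relations are $d\cdot\delta_\nu=\delta_\nu$, $d\cdot\kappa_0=\kappa_1$, $d\cdot\kappa_1=\kappa_2$, and that $d$ is trivial below $\kappa_0$ and below each $\delta_\nu$.

A \emph{block} is a table with a marked copy of $H$. Embeddings and extensions of blocks must preserve the marks. In any block, $\delta_\nu,\kappa_0,\ldots$ denote its own marked points.
\end{definition}

\begin{definition}\label{def:demand}
Let $P\subseteq Q$ be blocks. There are two kinds of \emph{demand} on $P$:
\begin{itemize}
\item A pair of points $(e,x)$ with $e\cdot x$ defined in $P$. The block $Q$ \emph{meets} it if $e\cdot y$ is defined in $Q$ for every $y\preceq x$ in $P$.
\item A marked point $\delta_\nu$. The block $Q$ \emph{meets} it if it has points $e\prec\kappa_0$ and $u\prec\delta_\nu$ such that:
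\begin{itemize}
\item $e\cdot y=y$ for every $y\prec\kappa_0$ in $P$,
\item $y\prec u$ for every $y\prec\delta_\nu$ in $P$,
\item $e$ is trivial below $u$, and $e\cdot u$ is defined with $u\prec e\cdot u$.
\end{itemize}
\end{itemize}
\end{definition}

\subsection{Worms}

A \emph{level} over $P$ is a pair $(x,n)\in P\times\mathbb N$. We put $(x,n)<(y,n')$ if $x\prec y$, or if $x\sim y$ and $n<n'$. A \emph{clock} is a finite multiset of levels. To compare clocks, we list them in non-increasing order and compare lexicographically, treating equivalent levels as equal. So a clock goes down when one of its levels is replaced by finitely many smaller ones. We write $+$ for the union of multisets.

\begin{definition}
A \emph{worm} $w$ consists of blocks $P_0,\ldots,P_r$, a clock $c_k$ over each $P_k$, and levels $a_k=(x_k,n_k)$ for $1\le k\le r$, called \emph{joints}, such that:
\begin{itemize}
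\item $x_k$ belongs to both $P_{k-1}$ and $P_k$,
\item these two blocks have the same points $\preceq x_k$ and induce the same table on them,
\item no other point of $P_k$ occurs in an earlier block.
\end{itemize}
An \emph{extension} of $w$ is a worm with the same clocks and joints whose blocks extend those of $w$. An \emph{embedding} of worms is an isomorphism followed by an extension. We write $w^c$ for $w$ with $c_r$ replaced by $c$, and $w[i,r]$ for the worm formed by blocks $i$ through $r$.
\end{definition}

The initial worm $W_N$ has the single block $H$, with clock $\{(\tau_1,0)\}$.

\subsection{The Game}

Two players, Prover and Builder, start from $W_N$. In each round Prover makes a move and Builder replies with the next worm.

\begin{definition}
At a worm $w$ with last block $P_r$, the moves and replies are as follows.
\begin{itemize}
\item \emph{Drop.} This requires $r>0$. The only reply is $w$ with its last block removed.
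\item \emph{Ask.} Prover chooses a clock $c<c_r$ over $P_r$ and a marked point $\delta_\nu$. A reply is an extension of $w^c$ by at most three points whose last block meets the demand $\delta_\nu$ on $P_r$.
\item \emph{Copy.} Prover chooses a clock $c<c_r$ and a level $m=(x,n)$ over $P_r$, and some $e\in P_r\cup\{\id\}$ with $e\cdot x$ defined. Let $i$ be least such that $x\in P_k$ and $m<a_k$ whenever $i<k\le r$.

A reply is a worm which consists of an extension $w'$ of $w^c$, then the joint $(e\cdot x,n)$, then a worm $w''$. There must be an embedding $g$ of $w^c[i,r]$ into $w''$ such that
\[g(y)=e\cdot y\quad\text{for every }y\preceq x\text{ in }P_r,\]
where $e\cdot y$ is computed in the last block of $w'$. Every point of the reply must belong to $w$ or to the range of $g$.
\end{itemize}
Builder wins if Prover has no move. Prover wins if Builder has no reply or the play is infinite.
\end{definition}

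A move has only finitely many replies up to isomorphism, and we can list them primitive recursively. So we can remove Builder from the picture by following all his replies at once.

\begin{definition}
A node of the tree $\Tr_N$ is a sequence $X_0,\ldots,X_l$ of finite sets of worms, taken up to isomorphism, together with a choice of one move for each worm in each $X_p$ with $p<l$. We require that $X_0=\{W_N\}$ and that $X_{p+1}$ is the set of all replies to the moves chosen for $X_p$.
\end{definition}

The tree $\Tr_N$ is primitive recursive, uniformly in $N$. An infinite branch amounts to a winning strategy for Prover.

\section{Infinitary Theory}\label{sec:inf}

Throughout this section we fix a function $f:\mathbb N\to\mathbb N$, which we think of as a possible counterexample to a $\Pi^1_1$ sentence.

\subsection{Language}

An \emph{object} over a table $P$ is a hereditarily finite set with the points of $P$ as atoms, or a point itself. Its \emph{support} is the set of points occurring in it. We write $s\prec x$ if every point in the support of $s$ is $\prec x$, and similarly $s\preceq x$. Embeddings act on objects. In particular $e\cdot s$ is defined when $e\cdot y$ is defined for all $y$ in the support of $s$. A relation on objects, given for every table, is \emph{invariant} if embeddings of tables preserve and reflect it. We code numbers and syntax as objects, keeping the different kinds distinguishable.

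We use two languages, both built with $\bot,\neg,\vee,\exists$.

\begin{definition}
The \emph{ramified language} has binary symbols $\varepsilon$ and $\approx$, a binary symbol $J_e$ for each point $e$, and symbols for the graphs of $+$, $\times$ and $f$. A \emph{name} is either a natural number or an expression $[x,\phi]$, where $x$ is a point and $\phi(v)$ is an $x$-formula with one free variable. Here an \emph{$x$-formula} is a ramified formula whose parameters are names $\prec x$ and which uses $J_e$ only for $e\preceq x$. We write $D_x$ for the set of names $\prec x$.

The \emph{outer language} has a symbol for each invariant relation which is arithmetical in $f$, including equality, and a further unary symbol $F$.

A \emph{ramified node} is a pair $\langle x,\sigma\rangle$ where $\sigma$ is an $x$-sentence. An \emph{outer node} is a pair $\langle x,\sigma\rangle$ where $\sigma$ is an outer sentence whose parameters are objects $\prec x$.
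\end{definition}

The name $[x,\phi]$ stands for $\{v\in D_x\mid\phi(v)\}$, as in ramified set theory, and $F(A)$ says that the ramified node $A$ is false. We express all the truth conditions through one relation $A\to B$, read ``$B$ is a successor of $A$''. The intention is that \emph{a node is true exactly when it has a false successor}.

\begin{definition}\label{def:succ}
The successors of a node are as follows.
\begin{enumerate}
\item $\langle x,\neg\sigma\rangle$ has the successor $\langle x,\sigma\rangle$.
\item $\langle x,\sigma\vee\sigma'\rangle$ has the successors $\langle x,\neg\sigma\rangle$ and $\langle x,\neg\sigma'\rangle$.
\item $\langle x,\exists v\,\sigma\rangle$ has the successors $\langle x,\neg\sigma(s)\rangle$. Here $s$ ranges over $D_x$ for a ramified node, and over all objects $\prec x$ for an outer node.
\item If $A$ is a ramified node, $\langle x,F(A)\rangle$ has the successor $A$.
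\item If $s\in D_y$, then $\langle x,s\eps[y,\phi]\rangle$ has the successor $\langle y,\neg\phi(s)\rangle$.
\item Suppose $s,t$ are not both numbers. Among those of $s,t$ which have the form $[y,\phi]$, take one with $\preceq$-greatest $y$, preferring $s$. Let $\phi_s(v)$ be $\psi(v)$ if $s=[y',\psi]$ with $y'\sim y$, and let it be $v\eps s$ otherwise. Define $\phi_t$ likewise. Then $\langle x,s\approx t\rangle$ has the successor $\langle y,\neg\beta\rangle$, where $\beta$ is the conjunction of
\begin{gather*}
\forall v\,\bigl(\neg\phi_s(v)\vee\exists v'(\phi_t(v')\wedge v\approx v')\bigr),\\
\forall v'\bigl(\neg\phi_t(v')\vee\exists v\,(\phi_s(v)\wedge v\approx v')\bigr).
\end{gather*}
\item Every other atomic sentence $\sigma$ is \emph{decided}: $\langle x,\sigma\rangle$ has the successor $\langle x,\bot\rangle$ if $\sigma$ is true, and has none otherwise. Here $J_e(s,t)$ is true if $e\cdot s=t$, $s\eps t$ is true if $s<t$ are numbers, $s\approx t$ is true if $s=t$, and $\bot$ and $F(s)$ are false. The remaining symbols have their given meanings.
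\end{enumerate}
\end{definition}

Put $|\bot|=0$ and $|\sigma|=1$ for other atomic $\sigma$. Put $|\neg\sigma|=|\sigma|+1$, $|\sigma\vee\sigma'|=\max(|\sigma|,|\sigma'|)+2$ and $|\exists v\,\sigma|=|\sigma|+2$. The \emph{rank} of a node is the level $\rk\langle x,\sigma\rangle=(x,|\sigma|)$. Cut-elimination will use only three facts about nodes: ranks and $\to$ are invariant, $\langle x,\sigma\rangle\preceq x$, and $A\to B$ implies $\rk B<\rk A$.

\subsection{Inference Rules}

A \emph{judgment} has the form $P\vdash^b\Gamma$, where $P$ is a block, $b$ is a level over $P$, and $\Gamma$ is a finite set of nodes over $P$, read disjunctively.

\begin{definition}
Each of the following rules has the conclusion $P\vdash^b\Gamma$.
\begin{itemize}
\item (Ax) There are $A,B\in\Gamma$ with $A\to B$. There are no premises.
\item (El) There are $A,B\in\Gamma$ and a point $e$ such that $e\cdot A$ is defined, $e\cdot A\to B$, and $\rk A\le b$. There are no premises.
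\item (Cut) For some node $A$ and level $b'<b$ over $P$, the premises are $P\vdash^{b'}\Gamma,A$ and all $Q\vdash^{b'}\Gamma,B$ such that $Q$ extends $P$ and $B$ is a successor of $A$ over $Q$.
\item (Ext) For some demand on $P$ and level $b'<b$ over $P$, the premises are all $Q\vdash^{b'}\Gamma$ such that $Q$ extends $P$ and meets the demand.
\end{itemize}
A set of judgments is \emph{locally correct} if each of its members is the conclusion of a rule whose premises are in the set. A judgment \emph{holds} if it belongs to a locally correct set.
\end{definition}

Extensions can keep inserting smaller points, so these proof-trees need not be well-founded. Since (Cut) branches over all extensions, a refutation of $A$ can be used on successors which did not exist when it was made. This is our version of the lifting in \cite{Towsner}.

The judgments which hold are closed under the rules. They are also closed under embeddings of blocks, enlarging $\Gamma$, and raising $b$. Indeed, the closure of a locally correct set under these three operations is locally correct, because an extension of an extension of $P$ is an extension of $P$. We use these facts without comment.

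\subsection{Embedding}

We reach set theory through an intermediate first-order theory. Its variables are meant to range over the objects $\prec\tau_0$ of a block.

\begin{definition}
The theory $\Sy$ is in the outer language, with constants for the marked points below $\tau_0$. Its axioms are:
\begin{itemize}
\item[(S1)] all $\forall\exists$ sentences without $F$ which are true in every block;
\item[(S2)] for ramified nodes $A$, $F(A)$ holds if and only if no successor $B$ of $A$ satisfies $F(B)$;
\item[(S3)] for ramified nodes $A$, if $e\cdot A=A'$ and $F(A)$ then $F(A')$;
\item[(S4)] if $x$ is a point, $e\cdot x$ is defined and $s\preceq x$, then $e\cdot s$ is defined;
\item[(S5)] for each $\nu$ and each $s\prec\kappa_0$ there are points $e\prec\kappa_0$ and $u\prec\delta_\nu$ such that $e\cdot s=s$, $e$ is trivial below $u$, $u\prec e\cdot u$, and every point $\prec\delta_\nu$ in the support of $s$ is $\prec u$;
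\item[(S6)] induction along the ordering of levels, for all formulas.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:embed}
If $\Sy$ is inconsistent then $H\vdash^{(\tau_0,k)}\emptyset$ holds for some $k$.
\end{lemma}
\begin{proof}
We write $\sigma$ for the outer node $\langle\tau_0,\sigma\rangle$. Call a finite set of outer formulas \emph{derivable} if there is a single $k$ such that $P\vdash^{(\tau_0,k)}\Gamma$ holds for every block $P$ and every instance $\Gamma$ of the set by objects $\prec\tau_0$ over $P$.

The sets $\{\sigma,\neg\sigma\}$, $\{\sigma\vee\sigma',\neg\sigma\}$, $\{\sigma\vee\sigma',\neg\sigma'\}$ and $\{\exists v\,\sigma,\neg\sigma(s)\}$ are instances of (Ax). A cut on the node $\neg\sigma$ is the usual cut rule. A cut on $\sigma$, with first premise $\{\sigma,\neg\sigma\}$, gives the rule
\begin{itemize}
\item[($\dagger$)] from $\Gamma,B$ for all successors $B$ of $\sigma$, over all extensions, infer $\Gamma,\neg\sigma$.
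\end{itemize}
This includes the usual rules for $\neg\neg$, $\neg\vee$ and $\neg\exists$. It also gives $\neg\sigma$ for each false decided $\sigma$. A true decided $\sigma$ follows from the axiom $\{\sigma,\bot\}$ by a cut on $\bot$. Each of these steps raises $k$ by one. So derivability is closed under first-order logic with equality, and it remains to derive the axioms of $\Sy$.

For (S1), given values over $P$ for the universal variables, there are witnesses over $P$. The resulting true quantifier-free sentence has a derivation of bounded height. For (S4) and (S5) we argue in the same way after one use of (Ext).

For (S2), note that $\{A,F(A)\}$ is an axiom, and that ($\dagger$) takes $\Gamma,A$ to $\Gamma,\neg F(A)$. If $A\to B$, the axiom $\{A,B\}$ therefore gives $\{\neg F(A),\neg F(B)\}$. Conversely, let $\chi$ say that $A$ has a successor satisfying $F$. For each successor $B$ of $A$, the axiom $\{B,F(B)\}$ gives $\{B,\chi\}$. A cut on $A$ then gives $\{F(A),\chi\}$.

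For (S3), the set $\{A,B\}$ is an instance of (El) for each successor $B$ of $A'$, since $\rk A<(\tau_0,0)$. A cut on $A'$ gives $\{A,F(A')\}$, and hence $\{\neg F(A),F(A')\}$.

For (S6), let $\mathrm{Prog}$ say that $\phi(a)$ holds whenever $\phi(a')$ holds for all levels $a'<a$. The set $\{\neg\mathrm{Prog},\phi(a)\}$ follows from the sets $\{\neg\mathrm{Prog},\phi(a')\}$, for $a'<a$ in all extensions, by a derivation which uses only (Ax) and (Cut). Its height is at least $1$ and at most some $K$ depending only on $\phi$. For $a=(x,n)$, give this set the bound $(x,K(n+1))$. The sets for $a'<a$ then have bounds at most $(x,Kn)$, which leaves room for the intermediate steps. All these judgments, closed under weakening and raising bounds, form a locally correct set. Since $x\prec\tau_0$, the set $\{\neg\mathrm{Prog},\phi(a)\}$ holds with bound $(\tau_0,0)$, and (S6) follows.
\end{proof}

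\begin{theorem}\label{thm:sets}
If $\Sy$ is consistent then $\BC_N$ has a model containing a function $f':\omega\to\omega$ which satisfies there the same arithmetical formulas that $f$ satisfies in $\mathbb N$.
\end{theorem}
\begin{proof}
Fix a model of $\Sy$. In this proof, points, numbers, names and nodes are those of the model. By (S1), the table axioms and the elementary facts about syntax hold, including the description of successors. By (S6), we have induction on numbers and along $\prec$ for definable properties.

\emph{Sets.} For an $x$-sentence $\sigma$, write $x\models\sigma$ if $F(\langle x,\sigma\rangle)$ fails. By (S2), this relation obeys the usual clauses for $\neg$, $\vee$ and quantification over $D_x$. The value of an atomic sentence does not depend on $x$, so $\varepsilon$ and $\approx$ become relations on names. By induction on $\sigma$, the statements $x\models\sigma$ and $y\models\sigma$ are equivalent when $x\sim y$. Definition \ref{def:succ} now gives:
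\begin{itemize}
\item $s\eps[x,\phi]$ if and only if $s\in D_x$ and $x\models\phi(s)$;
\item $s\approx t$ if and only if for each $v\eps s$ there is $v'\eps t$ with $v\approx v'$, and for each $v'\eps t$ there is $v\eps s$ with $v\approx v'$.
\end{itemize}
Preorder the names by putting the numbers first, in their usual order, and then the names $[x,\phi]$ according to $x$. The $\varepsilon$-members of a name come strictly before it. Induction along this preorder shows that $\approx$ is an equivalence relation; for transitivity, induct on the latest of the three names. Let $s\in t$ mean that $s\approx s'\eps t$ for some $s'$. This respects $\approx$, and we let $U_x$ be $(D_x/{\approx},\in)$.

Each $U_x$ is extensional, and is a transitive substructure of $U_y$ when $x\preceq y$. It satisfies Foundation: in a nonempty set, take an element with an earliest name. Furthermore:
\begin{itemize}
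\item[($*$)] if $x\prec y$, the classes of the names in $D_x$ satisfying a given $x$-formula form an element of $U_y$.
\end{itemize}
In particular $U_x$ is an element of $U_y$, with the name $[x,\neg\bot]$.

\emph{Embeddings.} Suppose $e\cdot x=y$ and let $A=\langle x,\sigma\rangle$ be a ramified node. By (S4), $e\cdot A$ is defined. If $A$ is false then so is $e\cdot A$, by (S3). If $A$ is true, it has a false successor $B$. Then $e\cdot B$ is defined by (S4), is a successor of $e\cdot A$ by (T2), and is false by (S3). So $e\cdot A$ is true.

Hence $s\mapsto e\cdot s$ induces an elementary embedding $\hat e:U_x\to U_y$. It sends $U_z$ to $U_{e\cdot z}$ for $z\prec x$. If $e$ is trivial below $z\preceq x$, it is the identity on $U_z$.

\emph{The axioms of $\ZF$.} Applying this to $d$, we find that $U_{\kappa_0}$ is an elementary substructure of $U_{\kappa_1}$, and that $\hat d:U_{\kappa_1}\to U_{\kappa_2}$ is elementary. We now argue as in Ackermann's set theory \cite{Reinhardt}. For parameters in $U_{\kappa_0}$, the sets required by Pairing, Union and Separation exist in $U_{\kappa_1}$ by ($*$). The set $U_{\kappa_0}$ itself witnesses Infinity and Collection there. By elementarity, these axioms hold in $U_{\kappa_0}$.

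For Power Set, let $Z\in U_{\kappa_1}$ be a subset of some $a\in U_{\kappa_0}$. Since $\hat d$ fixes $a$ and its elements, $\hat d(Z)=Z$. So $\hat d(Z)\in U_{\kappa_1}=\hat d(U_{\kappa_0})$, and therefore $Z\in U_{\kappa_0}$. By ($*$), $a$ has a power set in $U_{\kappa_1}$, and hence in $U_{\kappa_0}$. So $\mathcal U=U_{\kappa_0}$ satisfies $\ZF$.

\emph{Berkeley cardinals.} Let $\alpha_\nu$ be the rank of $U_{\delta_\nu}$ in $\mathcal U$, so $\alpha_1<\cdots<\alpha_N$. In $\mathcal U$, let $\eta<\alpha_\nu$, let $M$ be transitive with $\alpha_\nu\in M$, and let $\beta$ be a limit ordinal with $M\in V_\beta$. Let $s$ be the tuple consisting of $\delta_\nu$, names in $D_{\kappa_0}$ for $M$ and $V_\beta$, and a name in $D_{\delta_\nu}$ for a set of rank at least $\eta$. By (S5) and (T1) there is a point $x$ with $s\prec x\prec\kappa_0$. Apply (S5) to $\langle s,x\rangle$, obtaining $e$ and $u$.

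The embedding $\hat e:U_x\to U_x$ fixes $M$ and $V_\beta$. Its restriction $j$ to $V_\beta$ is a subset of $V_\beta$ which is defined by an $e$-formula, using $J_e$ on the $\varepsilon$-members of $[x,\neg\bot]$. So $j\in\mathcal U$ by ($*$). It preserves each standard formula over $V_\beta$, including the definition of satisfaction for $M$, and it fixes the natural numbers. So $\mathcal U$ regards $j\restriction M$ as an elementary embedding of $M$ into itself.

Now $j$ is the identity on the transitive set $U_u$, while $U_u\in U_{e\cdot u}=j(U_u)$. So $\crit j=\rank U_u$. By the choice of $u$, this lies strictly between $\eta$ and $\alpha_\nu$. Thus $\alpha_\nu$ is Berkeley in $\mathcal U$.

\emph{Arithmetic.} The numbers are definable in the ramified language, as the domain of $f$. By ($*$) they form a set in $U_{\kappa_1}$. The members of each number are the smaller numbers, so distinct numbers name distinct sets. This set is a limit ordinal whose nonzero elements are all successors, so it is $\omega$. The graphs of $+$, $\times$ and $f$ belong to $U_{\kappa_1}$ by ($*$), and to $\mathcal U$ by the argument for Power Set. Finally, every arithmetical formula in $f$ defines an invariant relation, and the clauses connecting it with its immediate subformulas are instances of (S1). So these graphs satisfy the first-order theory of $(\mathbb N,+,\times,f)$.
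\end{proof}

\subsection{Cut-Elimination}

We read a proof from the root upward, always entering the first premise of a cut and storing the other premises for later. A worm records the shape of what has been stored.

\begin{definition}
A pair $(A,b)$ is \emph{refuted over $\Gamma$ in $P$} if $Q\vdash^b\Gamma,B$ holds for every extension $Q$ of $P$ and every successor $B$ of $A$ over $Q$.

Let $w$ be a worm. For each $k\le r$ let $L_k$ be a finite list of pairs $(A,b)$ over $P_k$, and let $\|L_k\|$ be the multiset of their second coordinates. Define
\begin{gather*}
\Delta_0=\emptyset,\qquad\Gamma_k=\Delta_k\cup\{A\mid A\text{ occurs in }L_k\},\\
\Delta_{k+1}=\{G\in\Gamma_k\mid\rk G<a_{k+1}\}.
\end{gather*}
These lists form a \emph{stack} on $w$ if:
\begin{itemize}
\item each pair in $L_k$ is refuted in $P_k$ over $\Delta_k$ together with the nodes which precede it in $L_k$,
\item $\|L_k\|\le c_k$ for $k<r$,
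\item for some $b$ with $\|L_r\|+\{b\}\le c_r$, the judgment $P_r\vdash^b\Gamma_r$ holds.
\end{itemize}
\end{definition}

A node of rank below $a_{k+1}$ is $\preceq x_{k+1}$, so $\Delta_{k+1}$ does consist of nodes over $P_{k+1}$. A stack on $w$ is also a stack on every extension of $w$.

\begin{lemma}\label{lem:step}
If $w$ carries a stack, then Prover has a move such that every reply has an initial segment which carries a stack.
\end{lemma}
\begin{proof}
We consider the rule which justifies $P_r\vdash^b\Gamma_r$.

Suppose it is (Cut), with node $A$ and level $b'$. Append $(A,b')$ to $L_r$ and pass to the first premise. This gives a stack on $w^c$, where $c=\|L_r\|+\{b',b'\}<c_r$. Prover plays Copy with this $c$, with $e=\id$, and with any level. Every reply begins with an extension of $w^c$.

Suppose it is (Ext), with level $b'$. Let $c=\|L_r\|+\{b'\}$. If the demand is $\delta_\nu$, Prover plays Ask. If it is $(e,x)$, she plays Copy with $e$ and the level $(x,0)$. Every reply begins with an extension of $w^c$ whose last block meets the demand, and we pass to the corresponding premise.

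The main case is (Ax) or (El). We have $A,B\in\Gamma_r$ with $e\cdot A\to B$, where $e=\id$ in the case of (Ax). Let $m=\rk A=(x,n)$, and let $i$ be the index which a Copy move associates with $m$. Let $j$ be greatest such that $A$ occurs in $L_j$, say in the pair $(A,b^*)$. Then $A\in\Delta_k$, and so $m<a_k$, whenever $j<k\le r$. Hence $i\le j$.

If $G\in\Delta_i$ then $i>0$ and $\rk G<a_i\le m$. So $G$ passes every later joint, and $\Delta_i\subseteq\Gamma_r$. Let
\[c=\begin{cases}\|L_r\|&\text{for (Ax)},\\ \|L_r\|+\{\rk G\mid G\in\Delta_i\}&\text{for (El)},\end{cases}\]
counting ranks with multiplicity. In the second case $m\le b$, so in both cases $c<c_r$. Prover plays Copy with $c$, $m$ and $e$.

Consider any reply, with its embedding $g$. We define a stack on the initial segment which ends with the copy of $P_j$. Keep the lists $L_0,\ldots,L_r$. In the case of (El), append to $L_r$ the pairs $(gG,\rk G)$ for $G\in\Delta_i$. These are refuted over $\Gamma_r$: since $gG=e\cdot G$, for every successor $C$ of $gG$ the set $\{G,C\}$ is an instance of (El) with bound $\rk G$. In the case of (Ax) we have $gG=G$ and append nothing. Give the copies of $P_i,\ldots,P_{j-1}$ the lists $gL_i,\ldots,gL_{j-1}$. Give the copy of $P_j$ the list $gL'$, where $L'$ is the part of $L_j$ before $(A,b^*)$.

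Let $\Delta'_k$ be the set of nodes which these lists pass to the copy of $P_k$. We claim that
\[g\Delta_k\cup\{B\}\subseteq\Delta'_k\qquad(i\le k\le j).\]
The nodes of $g\Delta_i\cup\{B\}$ are all present at the end of block $r$. Their ranks are below $gm=\rk(e\cdot A)$, which is the new joint. This gives the claim for $k=i$. The later joints are the levels $ga_k>gm$, so the claim follows by induction on $k$.

By the claim and closure under embeddings, all the copied pairs are refuted as required. Moreover $gA=e\cdot A\to B$. This also holds in the copy of $P_j$, which agrees with block $r$ of the reply on the points $\preceq e\cdot x$. So we can apply the refutation $(gA,gb^*)$ to the successor $B$. Since $B\in\Delta'_j$, this gives the judgment required in the last block, with bound $gb^*$.

Finally, the new list for block $r$ has multiset $c$. For $i\le k\le j$, the multiset $\|L_k\|$ is at most the clock of $P_k$ in $w^c$, and $\|L'\|+\{b^*\}\le\|L_j\|$. Since $g$ preserves these inequalities, the conditions on clocks hold.
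\end{proof}

\begin{theorem}\label{thm:prover}
If $\Sy$ is inconsistent then $\Tr_N$ has an infinite branch.
\end{theorem}
\begin{proof}
Call a worm \emph{live} if some initial segment of it carries a stack. By Lemma \ref{lem:embed}, the empty list is a stack on $W_N$. At any live worm Prover has a move all of whose replies are live. If a proper initial segment carries a stack she plays Drop, and otherwise she uses Lemma \ref{lem:step}. Always choosing the least such move gives an infinite branch.
\end{proof}

It is essential that $\preceq$ is only a preorder. Kunen's theorem takes the following form in our setting.

\begin{cor}
If $N\ge1$ and all tables are required to be linearly ordered, then Prover wins.
\end{cor}
\begin{proof}
We repeat this section for linearly ordered tables, adding one decided relation to the ramified language. It compares names first by a numerical code for their isomorphism type as objects over a linear order, and then lexicographically by their supports. In a model of $\Sy$, every nonempty definable class of names has a least element: minimize the code, and then show by induction on $l$ that the first $l$ points of the support can be minimized.

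So ($*$) gives a choice set in $U_{\kappa_1}$ for each disjoint family of nonempty sets in $\mathcal U$, and $\mathcal U$ satisfies choice. By Lemma \ref{lem:berk}(1) and Kunen's theorem \cite{Kunen}, $\ZFC$ refutes the existence of a Berkeley cardinal. So this version of $\Sy$ is inconsistent.
\end{proof}

\section{Ordinals}

We now show how Builder uses Berkeley cardinals. We work in $\ZF$ and code worms as elements of $V_\omega$.

\subsection{Ordinal Bounds}

\begin{definition}
A \emph{frame} is a countable transitive model $M$ of $\ZF$ together with an ordinal $\theta$ which is worldly in $M$. We write $o(M)$ for the least ordinal not in $M$. The \emph{reserve} of the frame is the order type of the set of worldly ordinals of $M$ above $\theta$.
\end{definition}

If $\xi$ is less than the reserve, cutting $M$ off at the $\xi$-th of these ordinals gives a frame with the same $\theta$, reserve $\xi$, and smaller $o(M)$.

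Suppose $\rho$ assigns sets to points. We then assign ordinals to levels and clocks by
\[|(x,n)|=\omega^2\cdot(\rank\rho(x)+1)+\omega\cdot n,\qquad|\{b_1,\ldots,b_l\}|=\omega^{|b_1|}\mathbin{\#}\cdots\mathbin{\#}\omega^{|b_l|},\]
where $\#$ is the natural sum. If $\rho$ is an embedding into the structure of Example \ref{ex:sets}, these assignments preserve the orderings.

\begin{definition}
A \emph{realization} of a worm consists of frames $(M_k,\theta_k)$ for $k\le r$ and a map $\rho$ on its points such that:
\begin{itemize}
\item[(R1)] $\rho$ embeds $P_k$ into $V_{\theta_k}^{M_k}$, with the structure of Example \ref{ex:sets}. For the marked points of $P_k$, $\rho(\kappa_0)$ is a worldly limit of worldly ordinals in $M_k$, and each $\rho(\delta_\nu)$ is Berkeley in $V_{\rho(\kappa_0)}^{M_k}$.
\item[(R2)] For $k\ge1$, $M_{k-1}$ and $M_k$ have the same $V_{|a_k|}$, and $o(M_k)<\theta_{k-1}$.
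\item[(R3)] The reserve of $M_k$ is $\theta_k\cdot|c_k|+o(M_{k+1})$, where $o(M_{r+1})=0$.
\end{itemize}
Its \emph{bound} is $o(M_0)$.
\end{definition}

We use two operations on realizations. Suppose first that the right side of (R3) is lowered for some frame $M_k$. We restore (R3) by cutting off $M_k$. This lowers $o(M_k)$, so we cut off $M_{k-1}$, and so on down to $M_0$. We call this \emph{trimming}. It preserves (R1) and (R2), and strictly lowers each of $o(M_k),\ldots,o(M_0)$.

Second, we can \emph{adjoin} an element of $V^{M_k}_{\theta_k}$ to $P_k$, if it is not already the value of a point of $P_k$. We add a point with this value, and share the point across neighboring joints $a_l$ for as long as its rank is at most that of $\rho(x_l)$. Each enlarged block takes its relations from its frame. By (R2), neighboring frames agree about the shared points. So the result is an extension of the worm, realized with the same frames.

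\subsection{Collapsing}

Let $s$ be a worm, $A$ a transitive set, $\rho_0$ a partial map from the points of $s$ into $A$, and $h$ an ordinal. Let $E(s,A,\rho_0,h)$ say that $s$ has a realization with bound $h$ whose map extends $\rho_0$ and whose first frame has $A$ as a rank initial segment.

\begin{lemma}\label{lem:collapse}
There is a formula $\Psi$ such that the following hold whenever $U$ is a countable transitive model of $\ZF$ and $A,h\in U$.
\begin{enumerate}
\item $E(s,A,\rho_0,h)$ holds if and only if $U\models\Psi(s,A,\rho_0,h)$.
\item Suppose $E(s,A,\rho_0,h)$ holds and $A=V^U_\mu$ for a limit $\mu>\omega$. Then $E(s,A,\rho_0,h')$ holds for some $h'$ which is the length of a prewellordering in $V_{\mu+1}^U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the absoluteness theorems of Mostowski and Shoenfield \cite[Chapter 25]{Jech}, which hold in $\ZF$: $\Sigma^1_1$ statements are absolute for transitive models of $\ZF$, and $\Sigma^1_2$ statements are absolute between such a model and its forcing extensions.

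The statement $E$ is $\Sigma^1_1$ in any reals coding $(A,\rho_0)$ and $h$. It asserts the existence of finitely many countable structures, their satisfaction relations, and certain isomorphisms. Their well-foundedness is witnessed by order embeddings of their ordinals into $h$. Let $\Psi$ say that $\Col(\omega,A\cup h)$ forces $E$. Since $U$ is countable, every condition belongs to a $U$-generic filter, and (1) follows from Mostowski absoluteness.

For (2), let $G$ be $U$-generic for $\Col(\omega,A)$, and let $G'$ be $U[G]$-generic for $\Col(\omega,h)$. The statement $\exists h'\,E(s,A,\rho_0,h')$ is $\Sigma^1_2$ in a real of $U[G]$. It holds in $U[G][G']$ by Mostowski absoluteness, so it holds in $U[G]$. A witness $h'$ there is countable in $U[G]$, and it really satisfies $E$.

Take a name and a condition forcing it to be a surjection from $\omega$ onto $h'$. Send each pair $(p,n)$, with $p$ below this condition, to the value at $n$ which $p$ decides, if there is one. This maps a subset of $A^{<\omega}\times\omega\subseteq A$ onto $h'$, and the map belongs to $U$. The induced prewellordering lies in $V^U_{\mu+1}$.
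\end{proof}

\begin{theorem}\label{thm:builder}
Suppose $w$ has a realization with bound $h_0$. Then every move at $w$ has a reply which has a realization with bound less than $h_0$.
\end{theorem}
\begin{proof}
For Drop, remove the last frame and trim.

For Ask, first trim to a realization of $w^c$. Work in $V^{M_r}_{\rho(\kappa_0)}$. Let $a$ list the values of the points $\prec\kappa_0$ of $P_r$, and choose a worldly $\gamma$ with $a\in V_\gamma$. By Lemma \ref{lem:berk}(1) there is an elementary $j:V_\gamma\to V_\gamma$ which fixes $a$, and whose critical point is below $\rho(\delta_\nu)$ and above the ranks of the values of all points $\prec\delta_\nu$. Adjoin $j$, $\crit j$ and $j(\crit j)$. The result meets the demand.

Now consider a Copy move, with $c$, $m=(x,n)$, $e$ and $i$. Let $s=w^c[i,r]$, $\mu=|m|$ and $A=V_\mu^{M_i}$. Let $\rho_0$ be the restriction of $\rho$ to the points $\preceq x$ of $P_r$, all of which lie in $P_i$. For $i<k\le r$ we have $\mu+\omega\le|a_k|$, so $M_i$ and $M_r$ have the same $V_{\mu+1}$.

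Trimming to the clock $c$ and discarding the frames before $M_i$ shows that $E(s,A,\rho_0,h)$ holds for some $h<o(M_i)$. We return to the untrimmed frames and apply Lemma \ref{lem:collapse}(2) with $U=M_i$. We may therefore assume that $h$ is the length of a prewellordering in $V_{\mu+1}^{M_i}=V_{\mu+1}^{M_r}$.

If $e$ is a point, let $j=\rho(e)$ and let $U=V^{M_r}_\gamma$ be its domain. If $e=\id$, let $\gamma=\theta_r$ and let $j$ be the identity on $U=V_\gamma^{M_r}$. In both cases $U\models\ZF$ and $\rho(x)\in U$. So $\mu<\gamma$, and hence $A,h\in U$. By Lemma \ref{lem:collapse}(1), $U\models\Psi(s,A,\rho_0,h)$. Applying $j$, and using Lemma \ref{lem:collapse}(1) again, we obtain
\[E\bigl(s,\;V^{M_r}_{j(\mu)},\;j\circ\rho_0,\;j(h)\bigr).\]

Take a realization of $s$ which witnesses this, and place its frames after $M_0,\ldots,M_r$. They realize a fresh copy of $s$; let $g$ be the copying map. Its first frame agrees with $M_r$ on $V_{j(\mu)}$, where $j(\mu)=|(gx,n)|$, and its bound is $j(h)<\gamma\le\theta_r$. So (R2) holds at the new joint.

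Adjoin to each side of this joint the values from the adjacent block whose rank is at most that of $j(\rho(x))$, and identify the corresponding points. For $y\preceq x$ in $P_r$, the point $g(y)$ has the value $j(\rho(y))$, so $g(y)=e\cdot y$. With the clock $c$ on block $r$, we therefore have a reply. Finally,
\[\theta_r\cdot|c|+j(h)<\theta_r\cdot|c_r|.\]
So trimming $M_r,\ldots,M_0$ gives a realization of the reply with a smaller bound.
\end{proof}

\subsection{Calculating the Ordinal}

We write $|T|$ for the supremum of the order types of the primitive recursive orderings which $T$ proves to be well-orderings. When $\Tr_N$ is well-founded, we write $o_N$ for the order type of its Kleene--Brouwer ordering.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item $\ZF$ proves that, for all $N$, if there are $N+1$ Berkeley cardinals then $\Tr_N$ is well-founded.
\item Every $\Pi^1_1$ theorem of $\BC_N$ is provable in $\ACA$ plus ``$\Tr_N$ is well-founded''.
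\item $\BC$ has the same $\Pi^1_1$ theorems as $\ACA+\{\text{``$\Tr_N$ is well-founded''}\mid N\in\mathbb N\}$.
\item If $\BC$ is $\Pi^1_1$-sound, then $|\BC|=\sup_No_N=\sum_No_N$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), let $\delta_1<\cdots<\delta_{N+1}$ be Berkeley. By Lemma \ref{lem:berk}(2), there are a worldly $\lambda<\delta_{N+1}$ and an elementary $d:V_\lambda\to V_\lambda$ with critical point above $\delta_1,\ldots,\delta_N$. Let $\kappa_0,\kappa_1,\kappa_2$ begin its critical sequence, and put $\tau_0=\lambda+1$ and $\tau_1=\lambda+2$. These sets form a copy of $H$ with the properties in (R1).

There is also a critical point $\kappa>\lambda$, and the worldly ordinals below $\kappa$ have order type $\kappa$. So we can choose worldly ordinals $\lambda<\theta<\eta<\kappa$ such that those strictly between $\theta$ and $\eta$ have order type $\theta\cdot|\{(\tau_1,0)\}|$. Pass to a forcing extension in which the ground model's $V_\eta$ is countable. There it gives a realization of $W_N$.

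Suppose $X_0,X_1,\ldots$ is an infinite branch of $\Tr_N$. By Theorem \ref{thm:builder}, in the extension every $X_l$ contains a worm with a realization, and the least bound of such a realization strictly decreases with $l$. This is impossible.

For (2), suppose $\BC_N$ proves $\forall f\,\phi(f)$ with $\phi$ arithmetical. If $\phi(f)$ fails, then $\Sy$ is inconsistent by Theorem \ref{thm:sets}, and $\Tr_N$ has an infinite branch by Theorem \ref{thm:prover}.

We check that $\ACA$ proves this implication. By compactness, the proof of Theorem \ref{thm:sets} gives one finite derivation of $\phi(f)$ from axioms of $\Sy$, independent of $f$. The instances of (S1) in it are elementary facts about tables, syntax and arithmetic, all provable in $\ACA$. We restrict the outer language to the finitely many symbols which occur. If $\phi(f)$ fails, the judgments constructed from this fixed derivation in Lemma \ref{lem:embed} form a set which is arithmetical in $f$. We add all instances of (Ax) and (El), close under embeddings, weakening and raising bounds, and use this set in place of the judgments which hold. Being live is then arithmetical in $f$, so $\ACA$ can form the branch.

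Part (3) follows from (1) and (2).

For (4), part (1) gives $o_0+\cdots+o_N<|\BC|$ for each $N$. So with $\Lambda=\sup_No_N$ we have $\Lambda\le\sum_No_N\le|\BC|$. We use the classical fact that $\ACA$, together with the well-foundedness of a primitive recursive well-ordering of type $\alpha$, has ordinal at most $\varepsilon_{\alpha+1}$. (It follows from embedding into $\omega$-logic, cut-elimination and the boundedness theorem; see \cite{Pohlers}.) By (2), $|\BC|\le\varepsilon_{\Lambda+1}$. But $\BC$ proves that $\varepsilon_X$ is a well-ordering whenever $X$ is. So $\Lambda<|\BC|$ would imply $\varepsilon_{\Lambda+1}<|\BC|$, a contradiction.
\end{proof}

For $N=0$, the proof of (1) needs only a rank-into-rank embedding with an inaccessible cardinal above it. So the bound $\varepsilon_{o_0+1}$ for $\ZFC$ and for second-order arithmetic does not rely on any choiceless axiom.

\begin{cor}
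$\ZF$ proves that $\BC$ is $\Pi^1_1$-sound if and only if every $\Tr_N$ is well-founded. In particular, if $\BC$ is consistent then it does not prove that every $\Tr_N$ is well-founded, although it proves each instance.
\end{cor}
\begin{proof}
Well-foundedness of $\Tr_N$ is a $\Pi^1_1$ sentence, so one direction follows from Theorem \ref{thm:main}(1). The other follows from Theorems \ref{thm:sets} and \ref{thm:prover}. The last sentence then follows from the second incompleteness theorem.
\end{proof}

\end{document}
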